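\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

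\title[Perelman's entropy and degenerations]{Perelman's entropy and degenerations of polarised manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every polarised manifold, and for every parameter $\lambda\leq 0$, the supremum of Perelman's $\mu$-functional over the K\"ahler class equals the infimum of an algebro-geometric invariant of test-configurations. This proves a conjecture of Inoue, and extends work of Dervan-Sz\'ekelyhidi from Fano manifolds to arbitrary polarisations.

The range of the parameter is optimal: for each $\lambda>0$ the equality fails on a curve of large genus. The main step is an inequality valid for all real $\lambda$, which also contains the difficult half of the formula for the infimum of the H-functional on a Fano manifold. The proof uses the K\"ahler-Ricci flow only for a short time.
\end{abstract}

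\maketitle

\section{Introduction}

When a polarised manifold carries no canonical K\"ahler metric, one would like to measure this failure both analytically and algebraically, and to show that the two measurements agree. For Fano manifolds this was done by Dervan-Sz\'ekelyhidi, who built on work of He~\cite{He} and Tian-Zhang-Zhang-Zhu~\cite{TZZZ}, and on the long time behaviour of the K\"ahler-Ricci flow~\cite{CW,CSW}.

\begin{theorem}\cite{DS}\label{thm:DS} For a Fano manifold $X$ of dimension $n$ and volume $V$,
\[ \inf_{\omega\in c_1(X)} H(\omega)=\sup_{\X}H(\X),\qquad \sup_{\omega\in c_1(X)}\mu(\omega)=nV-\sup_{\X}H(\X). \]
\end{theorem}

Here $H(\omega)=\int_X he^h\omega^n$ is formed from the Ricci potential, $\mu$ is Perelman's functional, and $H(\X)$ is an invariant of test-configurations. Hisamoto~\cite{His23} later obtained the first equality using multiplier ideals. Han-Li~\cite{HL} proved that the optimal degeneration is unique, and Blum-Liu-Xu-Zhuang~\cite{BLXZ} constructed it algebraically for log Fano pairs. All of these results concern the anticanonical polarisation.

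In this paper $(X,L)$ is an arbitrary polarised manifold. There is then no Ricci potential, but Perelman's functional~\cite{Per} still makes sense. For $\lambda\in\R$, a K\"ahler metric $\omega$ and a smooth positive probability measure $\nu=e^{-f}\omega^n$, let
\[ W_\lambda(\omega,\nu)=\int_X\big(S(\omega)+|\nabla f|^2+\lambda f\big)e^{-f}\omega^n,\qquad \mu_\lambda(\omega)=\inf_\nu W_\lambda(\omega,\nu). \]
Up to normalisation $\mu_1$ is the functional $\mu$ above, while $\mu_0(\omega)$ is the lowest eigenvalue of $-4\Delta+S(\omega)$. Inoue~\cite{Ino1,Ino2} showed that for $\lambda\leq0$ the critical points of $\mu_\lambda$ in $c_1(L)$ are the $\mu$-cscK metrics, which include the metrics of constant scalar curvature. He also attached an invariant $\mu_\lambda(\X,\cL,\rho)$ to a test-configuration $(\X,\cL)$ and a scaling parameter $\rho>0$ (Definition~\ref{defn:mu}), and showed that it bounds $\mu_\lambda(\omega)$ from above. He proved that this bound is sharp for $\lambda\leq0$ when a $\mu$-cscK metric exists, and conjectured that it is always sharp in this range (see \cite[Section 1.2.5]{Ino3} and \cite[Conjecture 1.14]{Ino2}). Our main result is a proof of this conjecture.

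\begin{theorem}\label{thm:main} Let $(X,L)$ be a polarised manifold and let $\lambda\leq0$. Then
\begin{equation}\label{eq:main}
\sup_{\omega\in c_1(L)}\mu_\lambda(\omega)=\inf_{(\X,\cL),\,\rho}\mu_\lambda(\X,\cL,\rho),
\end{equation}
where the infimum is over all test-configurations for $(X,L)$ and all $\rho>0$.
\end{theorem}

The supremum is over smooth K\"ahler metrics, so no completion is needed on either side. We deduce Theorem~\ref{thm:main} from the following statement, in which $\lambda$ may have either sign.

\begin{theorem}\label{thm:selection} Let $(X,L)$ be a polarised manifold and let $\lambda\in\R$. Let $\omega\mapsto\nu_\omega$ be a map from K\"ahler metrics in $c_1(L)$ to smooth positive probability measures, continuous for the $C^\infty$ topologies. Then
\[ \sup_{\omega\in c_1(L)}W_\lambda(\omega,\nu_\omega)\geq\inf_{(\X,\cL),\,\rho}\mu_\lambda(\X,\cL,\rho). \]
\end{theorem}

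If $\lambda\leq0$ we can choose $\nu_\omega$ to be almost minimising, and this gives Theorem~\ref{thm:main}. If $X$ is Fano and $\lambda=1$, the choice $\nu_\omega=V^{-1}e^h\omega^n$ gives the difficult half of the first equality in Theorem~\ref{thm:DS}, in the formulation of \cite{His23,HL}; see Corollary~\ref{cor:fano}. Since Theorem~\ref{thm:DS} concerns a positive value of $\lambda$, one might hope that \eqref{eq:main} holds for all $\lambda$. It does not.

\begin{theorem}\label{thm:counter} For every $\lambda>0$ there is a polarised curve $(X,L)$ on which the left hand side of \eqref{eq:main} is strictly smaller than the right hand side.
\end{theorem}

Thus \eqref{eq:main} holds for all polarised manifolds if and only if $\lambda\leq0$. We do not address whether the infimum in \eqref{eq:main} is attained.

To prove Theorem~\ref{thm:selection} we run the K\"ahler-Ricci flow for a short time $s$, from the class $L-sK_X$ to the class $L$. Perelman's monotonicity formula turns a bound $W_\lambda\leq c$ into an inequality between relative entropies, which involves no derivatives. A fixed point argument then produces arbitrarily long paths of potentials, along which the flow reduces the quantity $\int_Xe^{-\dot\varphi}\omega_\varphi^n$ by at most a factor of about $e^{-cs}$. On the algebraic side the flow is replaced by passage to a log canonical model. A semiconvexity estimate, uniform over all test-configurations, converts the resulting finite difference into the derivative that defines $\mu_\lambda(\X,\cL,\rho)$.

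The closest result for general polarisations is Hisamoto's recent proof~\cite{His26} of Donaldson's conjecture~\cite{Don} on the Calabi functional, which uses work of Xia~\cite{Xia} and Trusiani~\cite{Tru}. Like him, we impose an equation on the terminal velocity of a geodesic, although our equation and its analysis are different. See also Sha~\cite{Sha} on positive scalar curvature. Darvas-Zhang~\cite{DZ25,DZ26} express the entropy term of the K-energy as a derivative along Aubin-Yau equations, and along the corresponding deformations of test-configurations by the log discrepancy. These devices appear in our proof as well, and the H\"older estimate in Section~\ref{sec:proof} is close to one of theirs. That relative K\"ahler-Ricci flows preserve positivity is due to Berman~\cite{Ber}. The use of the minimal model program to improve a test-configuration goes back to Li-Xu~\cite{LX}, and the passage from rays to test-configurations is that of Berman-Boucksom-Jonsson~\cite{BBJ}.

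\

\noindent{\bf Notation and conventions:} Throughout, $X$ is a connected complex projective manifold of dimension $n$, and $L$ is an ample $\Q$-line bundle. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\Ric\nu=-dd^c\log\nu$ for a volume form $\nu$. Traces are taken with respect to the K\"ahler metric at hand: $S(\omega)=\tr\Ric\omega^n$, $\Delta f=\tr dd^cf$ and $|\nabla f|^2=\tr(\frac{i}{2\pi}\partial f\wedge\bar\partial f)$. We set $\Ent(\nu|\sigma)=\int_X\log(\nu/\sigma)\,\nu$. For a probability measure $\nu$, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\int_Xu\,\nu\leq\Ent(\nu|\sigma)+\log\int_Xe^u\sigma.
\end{equation}

\section{The $\mu$-invariant}

\subsection{Analytic aspects}

For $\nu=e^{-f}\omega^n$ we write $W_\lambda(\omega,\nu)=\cF(\omega,\nu)-\lambda\Ent(\nu|\omega^n)$, where
\begin{equation}\label{eq:F}
\cF(\omega,\nu)=\int_X(S(\omega)+|\nabla f|^2)\,\nu=\int_X\tr_\omega(\Ric\nu)\,\nu.
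\end{equation}

\begin{lemma}\label{lem:selection} Let $\lambda\leq0$ and $c>\sup_{\omega\in c_1(L)}\mu_\lambda(\omega)$. Then there is a continuous map $\omega\mapsto\nu_\omega$ with $W_\lambda(\omega,\nu_\omega)<c$ for all $\omega\in c_1(L)$.
\end{lemma}

\begin{proof} As $\nu$ varies, the open sets $\{\omega:W_\lambda(\omega,\nu)<c\}$ cover the metrisable space of K\"ahler metrics in $c_1(L)$. Since $\lambda\leq0$, the function $W_\lambda(\omega,\nu)$ is convex in $\nu$. So we can combine the measures $\nu$ using a locally finite partition of unity.
\end{proof}

We next collect the pluripotential theory that we need. Let $\omega_0$ be a K\"ahler form in a rational class. We write $\cH(\omega_0)$ for the smooth K\"ahler potentials, $\omega_u=\omega_0+dd^cu$, and $\mathcal{E}^1$ for the potentials of finite energy. The Monge-Amp\`ere energy $E$ is normalised by $E(0)=0$ and $dE_u(v)=\int_Xv\,\omega_u^n$. It is increasing, concave, and upper semicontinuous in $L^1$.

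A path $\Phi_t$ is a \emph{subgeodesic} if it is $\omega_0$-plurisubharmonic on the product of $X$ with an annulus, where $t=-\log|z|^2$. Subgeodesics are convex in $t$. For a smooth path in $\cH(\omega_0)$ the condition is
\[ Q(\Phi):=\ddot\Phi-|\nabla\dot\Phi|^2\geq0. \]
The \emph{geodesic} between two potentials is the largest subgeodesic with boundary values at most the given ones. The energy $E$ is convex along subgeodesics and affine along geodesics.

\begin{enumerate}[(P1)]
\item The geodesic $\Phi$ between two points of $\cH(\omega_0)$ is a $C^1$ limit, on $X\times[0,T]$, of smooth subgeodesics in $\cH(\omega_0)$ with the same endpoints~\cite{Chen}. The measure $(\dot\Phi_t)_*\omega_{\Phi_t}^n$ is independent of $t\in[0,T]$~\cite{Bern}, and its first moment is the slope of $E(\Phi_t)$.
\item Convergence in the $d_1$ metric on $\mathcal{E}^1$ is equivalent to convergence in $L^1$ together with convergence of $E$. The measure $\omega_v^n$ (with the weak topology), the integral $\int_Xu\,\omega_v^n$, and the points of a geodesic are $d_1$-continuous in the data~\cite{Dar,BBEGZ,BDL}. A set on which $|\sup u|$ and $\int_X\log(\omega_u^n/\omega_0^n)\,\omega_u^n$ are bounded is relatively $d_1$-compact, and this entropy is lower semicontinuous~\cite{BBEGZ}. By convexity of the K-energy~\cite{BB17,BDL}, the entropy is bounded along a geodesic if it is finite at the endpoints.
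\item For every $\Lambda>0$ and all $u\in\mathcal{E}^1$ with $u\leq0$ we have $\log\int_Xe^{-\Lambda u}\omega_0^n\leq C_\Lambda(1-E(u))$~\cite{BB22}. In particular, on each of the $L^1$-compact sets
\[ \cS_C=\{u\in\mathcal{E}^1:u\leq C,\ E(u)\geq-C\}, \]
the integral $\int_Xe^{\Lambda|u|}\omega_0^n$ is bounded, for every $\Lambda$.
\end{enumerate}

\subsection{Algebraic aspects}\label{sec:alg}

A \emph{model} is a smooth variety $\X$ with a $\C^*$-equivariant projective morphism to $X\times\C$ which is an isomorphism over $\C^*$, such that the central fibre $\X_0=\sum b_iY_i$ has simple normal crossings. Let $\pi:\X\to X$ be the projection, and let $Y_0$ be the strict transform of $X\times\{0\}$. For a collection $u=(u_i)$ of real numbers we set $D_u=\sum b_iu_iY_i$, and we also regard $u$ as the function equal to $u_i$ on $Y_i$. We consider equivariant classes $\cM=\pi^*M+D_u$, where $M$ is a real divisor class on $X$. An example is
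\[ \cK=K_{\X/\C}+\X_{0,\mathrm{red}}-\X_0=\pi^*K_X+D_A,\qquad\text{where } A_i\geq0,\ A_0=0. \]
A \emph{test-configuration} for $(X,L)$ is a model together with a semiample $\Q$-line bundle $\cL=\pi^*L+D_\phi$. Every normal ample test-configuration pulls back to one of these, and the invariants below are unchanged by pullback~\cite{BHJ,Ino2}.

Fix $\rho>0$. An $S^1$-invariant metric on $\cM$ has a curvature form $\beta$ and a moment map $m$, with the sign chosen so that the flat metric on $\mathcal{O}(\X_0)$ has $m=1$. Write $\widehat\cM=\beta-\rho m$ for the equivariant curvature, and $\int_{\X_0}=\sum b_i\int_{Y_i}$. By the equivariant Stokes theorem,
\[ Z_\rho(\cM)=n!\int_{\X_0}e^{\widehat\cM}=\int_{\X_0}e^{-\rho m}\beta^n \]
is independent of the metric. It is an analytic function of $\cM$. We write $Z=Z_1$, so that $Z_\rho(\cM)=\rho^{-n}Z(\rho\cM)$.

For a test-configuration, a multiple $k\cL$ is generated by finitely many sections $z^{-j}\pi^*\zeta$ with $\zeta\in H^0(X,kL)$. We always use the resulting Fubini-Study metric. Its curvature $\Omega$ is semipositive, and $m_*\Omega^n$ is the Duistermaat-Heckman measure. The function $m$ is a weighted average of the numbers $j/k$ over those sections that do not vanish at the given point. All of the sections have $j\leq k\phi_0$, and one that does not vanish identically on $Y_i$ has $j\geq k\phi_i$. Hence
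\begin{equation}\label{eq:mbound}
\phi_i\leq m\leq\phi_0\quad\text{on }Y_i.
\end{equation}
Over $0<|z|\leq1$ this metric is given by a smooth subgeodesic $\Gamma_t=\frac1k\log\sum e^{jt}|\zeta|^2$. If $e_i$ is the section defining $Y_i$, then
\begin{equation}\label{eq:Gamma}
\Gamma=-\sum b_i\phi_i\log|e_i|^2+O(1),\qquad \Gamma_t\leq\phi_0t+O(1).
\end{equation}
We will use the following results of Phong-Sturm~\cite{PS07,PS10} and Hisamoto~\cite{His16}.
\begin{enumerate}
\item[(P4)] From each smooth K\"ahler potential $u$ there is a geodesic ray $\Theta_t$ with $\Theta-\Gamma$ bounded. The measure $(\dot\Theta_0)_*\omega_u^n$ is the Duistermaat-Heckman measure, so that $Z_\rho(\cL)=\int_Xe^{-\rho\dot\Theta_0}\omega_u^n$.
\end{enumerate}

\begin{definition}\label{defn:mu} \cite{Ino1,Ino2} Let $G=e^{-\rho m}/Z_\rho(\cL)$. The \emph{$\mu$-invariant} of $(\X,\cL,\rho)$ is
\[ \mu_\lambda(\X,\cL,\rho)=-\frac{d}{d\eps}\Big|_{\eps=0}\log Z_\rho(\cL+\eps\cK)-\lambda\int_{\X_0}G\log G\ \Omega^n. \]
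\end{definition}

In Inoue's notation $\check\mu^{2\pi\lambda}=-2\pi(\mu_\lambda-\lambda n-\lambda\log n!)$, both for metrics and for test-configurations. Our invariant is his non-Archimedean one. It agrees with the invariant of \cite{Ino1} after a base change making the central fibre reduced~\cite[Section 1.1]{Ino2}.

\begin{theorem}\cite[Theorem 1.5]{Ino1}\label{thm:inoue} For all $\lambda\in\R$, $\omega\in c_1(L)$ and $(\X,\cL,\rho)$ we have $\mu_\lambda(\omega)\leq\mu_\lambda(\X,\cL,\rho)$.
\end{theorem}

Let $\alpha$ be an equivariantly closed form. For $i\neq j$, the equivariant Poincar\'e-Lelong formula gives $\int_{Y_i}\widehat Y_j\,\alpha=\int_{Y_i\cap Y_j}\alpha$, which is symmetric in $i$ and $j$. Since $\widehat\X_0=-\rho$, it follows that
\begin{equation}\label{eq:vertical}
\int_{\X_0}\widehat D_u\,\alpha=-\rho\int_{\X_0}u\,\alpha.
\end{equation}
The differential of $\log Z_\rho$ at $\cL$ therefore satisfies
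\begin{equation}\label{eq:dZ}
\begin{gathered}
d\log Z_\rho[D_u]=-\rho\int_{\X_0}u\,G\,\Omega^n,\\
d\log Z_\rho[\cL]=\int_{\X_0}(n-\rho m)G\,\Omega^n=n+\log Z_\rho(\cL)+\int_{\X_0}G\log G\ \Omega^n.
\end{gathered}
\end{equation}

The next result says that $\log Z$ is semiconvex, with a constant that depends neither on the model nor on the size of the test-configurations.

\begin{proposition}\label{prop:semiconvex} Let $\cL,\cL'$ be positive real multiples of test-configurations on the same model. Suppose that their classes on $X$ contain K\"ahler forms $\omega,\omega'$ with $\pm(\omega'-\omega)\leq\eps\omega$, where $\eps\leq1/2$. Then
\[ \log Z(\cL')\geq\log Z(\cL)+d\log Z[\cL'-\cL]-4n^2\eps^2, \]
where the differential is taken at $\cL$.
\end{proposition}

\begin{proof} We estimate the Hessian of $Z$ at an arbitrary point of the segment between the two classes. For the moment we denote this point by $\cL=\pi^*L+D_\phi$, and the corresponding K\"ahler form by $\omega$. Taking the convex combination of the two Fubini-Study metrics, we have $\Omega\geq0$, and $y:=m-\phi\geq0$ on $\X_0$ by \eqref{eq:mbound}. The Hessian is
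\[ B(\cM,\cM')=n!\int_{\X_0}\widehat\cM\,\widehat{\cM'}\,e^{\Omega-m}. \]
Consider the positive measures
\[ \sigma_0=e^{-m}\Omega^n,\qquad\sigma_1=ne^{-m}\omega\wedge\Omega^{n-1},\qquad\sigma_2=n(n-1)e^{-m}\omega^2\wedge\Omega^{n-2} \]
on $\X_0$. On $Y_i$ write $D_v=v_i\X_0+\sum_jb_j(v_j-v_i)Y_j$. Then \eqref{eq:vertical} gives
\[ B(D_u,D_v)=\int uv\,\sigma_0+\cD(u,v), \]
where
\[ \cD(u,v)=\frac{n!}{2}\sum_{i\neq j}b_ib_j(u_i-u_j)(v_i-v_j)\int_{Y_i\cap Y_j}e^{\Omega-m}. \]
The form $\cD$ is positive semidefinite, and $\cD(|u|,|u|)\leq\cD(u,u)$. We also have
\begin{gather*}
B(D_u,\cL)=-\int u(n-m)\sigma_0,\qquad B(D_u,\pi^*L)=-\int u\,\sigma_1,\\
B(\cL,\cL)=\int((n-m)^2-n)\sigma_0,\qquad B(\pi^*L,\cL)=\int(n-1-m)\sigma_1,
\end{gather*}
and $B(\pi^*L,\pi^*L)=\int\sigma_2$. Substituting $\pi^*L=\cL-D_\phi$, we get
\begin{gather}
\int u\,\sigma_1=\int u(n-y)\sigma_0+\cD(u,\phi),\label{eq:sigma1}\\
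\int\sigma_2=\int(n-1-y)\sigma_1=\int((n-y)^2-n)\sigma_0+\cD(\phi,\phi).\label{eq:sigma2}
\end{gather}
Since $y\geq0$, taking $u=1$ in \eqref{eq:sigma1} gives $\int\sigma_1\leq nZ$. Then \eqref{eq:sigma2} gives
\[ \int\sigma_2\leq n(n-1)Z,\qquad\int(n-y)^2\sigma_0+\cD(\phi,\phi)\leq n^2Z. \]
Applying the Cauchy-Schwarz inequality to \eqref{eq:sigma1}, with $|u|$ in place of $u$, we find
\[ \int|u|\,\sigma_1\leq nZ^{1/2}B(D_u,D_u)^{1/2}. \]

Now let $\cM=\pi^*M+D_u$, where $M$ contains a form $\theta$ with $\pm\theta\leq\delta\omega$. Summing $(\delta\omega\pm\theta)^2\wedge\Omega^{n-2}\geq0$ over both signs gives $B(\pi^*M,\pi^*M)\geq-\delta^2\int\sigma_2$. Hence
\[ B(\cM,\cM)\geq B(D_u,D_u)-2\delta\int|u|\,\sigma_1-\delta^2\int\sigma_2\geq-2n^2\delta^2Z. \]
Apply this to $\cM+t\X_0$ with $t=d\log Z[\cM]$. The left hand side becomes $Z$ times the second derivative of $\log Z$ in the direction $\cM$. So this second derivative is at least $-2n^2\delta^2$. Along our segment we can take $\delta=2\eps$, and the result follows from Taylor's formula.
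\end{proof}

From now on we fix $\lambda\in\R$ and a K\"ahler form $\omega\in c_1(L)$. The letter $C_0$ will denote constants that depend only on $X,\omega,\lambda$. For a small rational number $s>0$ we set
\[ L'=L-sK_X,\qquad p=1+\lambda s. \]

\begin{proposition}\label{prop:lc} Let $\cL'=\pi^*L'+D_{\phi'}$ be a test-configuration for $(X,L')$. After passing to a higher model, there is a test-configuration $\cL=\pi^*L+D_\phi$ for $(X,L)$ with $\phi\leq\phi'+sA$ and
\[ s\,\mu_\lambda(\X,\cL,1)\leq p\log Z_{1/p}(\cL')-\log Z(\cL)+C_0s^2. \]
\end{proposition}

\begin{proof} Let $\delta>0$ be small and rational, and let $D$ be a general member of $|ks^{-1}\cL'|$ for large divisible $k$. The pair $(\X,\X_{0,\mathrm{red}}-\delta\X_0+k^{-1}D)$ is klt. Its log canonical divisor is $\Q$-linearly equivalent to $s^{-1}(\cL'+s\cK)$, which is ample over $\C^*$. By \cite[Theorem 1.2]{BCHM} it has a log canonical model $\X^c$ over $\C$. This is the Proj of the section ring of $\cL'+s\cK$, so it inherits the $\C^*$-action.

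Replace $\X$ by a model dominating both $\X$ and $\X^c$. This changes $\cK$ by an effective exceptional divisor, as $(\X,\X_{0,\mathrm{red}})$ is log canonical. Since the map to $\X^c$ is a birational contraction, we obtain
\[ \cL'+s\cK=\cL+N, \]
where $\cL$ is pulled back from an ample $\Q$-line bundle on $\X^c$, and $N\geq0$ is a divisor in $\X_0$ that is exceptional over $\X^c$. In particular $\phi\leq\phi'+sA$. Moreover $\Omega^n$ vanishes on the components of $N$, so $d\log Z[N]=0$ at $\cL$ by \eqref{eq:dZ}.

The class $L'/p$ contains $(\omega+s\Ric\omega^n)/p=\omega+O(s)$, and $p(\cL'/p-\cL)=N-s\cK-\lambda s\cL$. Proposition~\ref{prop:semiconvex} and \eqref{eq:dZ} give
\begin{align*}
p\log Z(\cL'/p)&\geq p\log Z(\cL)-s\,d\log Z[\cK+\lambda\cL]-C_0s^2\\
&=\log Z(\cL)+s\,\mu_\lambda(\X,\cL,1)-n\lambda s-C_0s^2.
\end{align*}
Finally $p\log Z_{1/p}(\cL')=p\log Z(\cL'/p)+np\log p$, and $p\log p\geq\lambda s$.
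\end{proof}

\section{The $\mu$-functional}

In this section we prove Theorems~\ref{thm:selection} and~\ref{thm:main}. We fix a continuous map $g\mapsto\nu_g$ as in Theorem~\ref{thm:selection}, and a number $c$ such that
\begin{equation}\label{eq:hyp}
W_\lambda(g,\nu_g)\leq c\quad\text{for all K\"ahler metrics }g\in c_1(L).
\end{equation}
For each small rational $s>0$ we will find a test-configuration with $\mu_\lambda(\X,\cL,1)\leq c+C_0s$. Constants other than $C_0$ may depend on $s$ and on the map $g\mapsto\nu_g$.

\subsection{The flow for a short time}

Let
\[ \omega_0=\omega+s\Ric\omega^n\in c_1(L'),\qquad\omega_r=\omega_0-r\Ric\omega_0^n,\qquad V_0=\int_X\omega_0^n. \]
We take $s\leq 1/2$ so small that $|\lambda|s\leq1/2$ and $\omega_r>0$ for $0\leq r\leq2s$. Note that $\omega_s\in c_1(L)$. For $\psi\in\cH(\omega_0)$, the equation
\begin{equation}\label{eq:flow}
\partial_ru_r=F_r:=\log\frac{(\omega_r+dd^cu_r)^n}{\omega_0^n},\qquad u_0=\psi,
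\end{equation}
has a smooth solution on $[0,2s]$, depending smoothly on $\psi$~\cite{TZ}. The metrics $g_r=\omega_r+dd^cu_r$ satisfy the K\"ahler-Ricci flow $\partial_rg_r=-\Ric g_r^n$. We write $\cR(\psi)=u_s\in\cH(\omega_s)$ and $\square=\partial_r-\Delta_{g_r}$. For $\Psi\in\cH(\omega_s)$, the notation $\omega_\Psi$ means $\omega_s+dd^c\Psi$.

The first lemma is Berman's observation~\cite{Ber}, in our setting.

\begin{lemma}\label{lem:subgeodesic} If $\Phi_t$ is a smooth subgeodesic in $\cH(\omega_0)$, then $\Psi_t=\cR(\Phi_t)$ is a smooth subgeodesic in $\cH(\omega_s)$, and $\int_Xe^{-\dot\Psi_t}\omega_{\Psi_t}^n$ is non-increasing in $t$.
\end{lemma}

\begin{proof} Differentiating \eqref{eq:flow} in $t$ gives $\square\dot u=0$ and $\square\ddot u=-|\nabla\bar\nabla\dot u|^2$. The Bochner formula gives $\square|\nabla\dot u|^2=-|\nabla\bar\nabla\dot u|^2-|\nabla\nabla\dot u|^2$. So $\square Q(u)\geq0$, and $Q(\Psi)\geq0$ by the maximum principle. The derivative of the integral is $-\int_XQ(\Psi)e^{-\dot\Psi}\omega_\Psi^n$.
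\end{proof}

\begin{lemma}\label{lem:barrier} Let $0<r\leq s$, $0<\eta<1$ and $q>1$. There is a constant $C$ such that for all $\psi\in\cH(\omega_0)$, and all smooth $v$ with $(1-\eta)\omega_r+dd^cv\geq0$,
\[ u_r\geq v-r\log\big\|e^{(v-\psi)/r}\big\|_{L^q(\omega_0^n)}-C. \]
\end{lemma}

\begin{proof} Adding a constant to $v$, we may assume that $k=e^{(v-\psi)/r}$ has norm one. Solve $(\omega_r+dd^c\chi)^n=b(k+1)\omega_0^n$ with $\sup\chi=0$~\cite{Yau}. The normalising constant satisfies $C^{-1}\leq b\leq C$, and $\chi\geq-C$ by Ko\l odziej's estimate~\cite{Kol}. The function $w=v+\eta\chi+r\log(\eta^nb)$ lies in $\cH(\omega_r)$ and satisfies
\[ (\omega_r+dd^cw)^n\geq\eta^nbk\,\omega_0^n\geq e^{(w-\psi)/r}\omega_0^n. \]
For $0\leq x\leq1$ we have $\omega_{xr}=(1-x)\omega_0+x\omega_r$. It follows that
\[ \underline u_{xr}=(1-x)\psi+xw+nr(x\log x-x) \]
is a subsolution of \eqref{eq:flow}. Hence $u_r\geq w-nr$.
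\end{proof}

Given $\psi$, we set $\nu_s=\nu_{g_s}$, and extend it backwards to a solution $\nu_r=e^{-f_r}g_r^n$ of the conjugate heat equation $\partial_re^{-f}=(-\Delta+S)e^{-f}$. These are smooth positive probability measures, and for any smooth $w$,
\begin{equation}\label{eq:duality}
\frac{d}{dr}\int_Xw\,\nu_r=\int_X\square w\ \nu_r.
\end{equation}
We write $\nu[\psi]=\nu_0$. It depends continuously on $\psi$.

\begin{lemma}\label{lem:perelman} Let $\nu=\nu[\psi]=e^{-f}\omega_\psi^n$ and $c_1=c+2n\lambda^2s$. Then
\begin{gather}
\Ent(\nu_s|g_s^n)\leq p\Ent(\nu|\omega_\psi^n)+c_1s,\label{eq:nash}\\
p\,\cF(\omega_\psi,\nu)\leq c_1+\lambda\Ent(\nu|\omega_\psi^n).\label{eq:F0}
\end{gather}
If $\psi\in\cS_C$, then there is a constant $C'$, independent of $\psi$, such that
\begin{equation}\label{eq:extra}
2s\int_X\log\frac{\omega_\psi^n}{\omega_0^n}\,\nu\leq C'-\int_X\psi\,\nu,\qquad e^{-f}\leq C'e^{-s\min S(\omega_\psi)}.
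\end{equation}
\end{lemma}

\begin{proof} Write $\Ent_r=\Ent(\nu_r|g_r^n)$ and $\cF_r=\cF(g_r,\nu_r)$. Then $\Ent_r'=\cF_r$, and Perelman's formula~\cite[Section 1]{Per} reads
\[ \cF_r'=\int_X\big(|\Ric\nu_r|^2+|\nabla\nabla f_r|^2\big)\nu_r\geq\frac1n\cF_r^2. \]
Let $\tau=1+\lambda(s-r)\geq1/2$. Then $(\tau\Ent_r)'=\tau\cF_r-\lambda\Ent_r$, which is at most $c$ when $r=s$, by \eqref{eq:hyp}. Also
\[ (\tau\Ent_r)''\geq\frac{\tau}{n}\cF_r^2-2\lambda\cF_r\geq-2n\lambda^2. \]
So $(\tau\Ent_r)'\leq c_1$ on $[0,s]$, which gives \eqref{eq:nash} and \eqref{eq:F0}.

Now let $\psi\in\cS_C$. Then $u_{s/2}$ is bounded above by the maximum principle, and below by Lemma~\ref{lem:barrier} with $v=0$ together with (P3). The smoothing estimates for \eqref{eq:flow} \cite{ST,GZ} bound $g_s^{-1}$ and every $C^k$ norm of $u_s$ in terms of $\|u_{s/2}\|_{L^\infty}$. Thus $g_s$ lies in a compact set of K\"ahler metrics, and by continuity $f_s$ is uniformly bounded. Since $\min S(g_r)$ is non-decreasing in $r$, the maximum principle for the conjugate heat equation gives the second inequality in \eqref{eq:extra}. For the first, we compute
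\[ \square\big((2s-r)F_r+u_r+nr\big)=\tr_{g_r}\omega_{2s}\geq0, \]
and apply \eqref{eq:duality}.
\end{proof}

\subsection{Destabilising subgeodesics}

The following is the main analytic step.

\begin{proposition}\label{prop:key} There is an integer $R>0$, depending on $s$, with the following property. For every $T\geq1$ there is a smooth subgeodesic $\Phi_t\in\cH(\omega_0)$, $0\leq t\leq T$, with $\Phi_0=0$ and $\Phi_t\leq Rt$, such that $\Psi_t=\cR(\Phi_t)$ satisfies
\[ p\log\int_Xe^{-\dot\Phi_0/p}\omega_0^n\leq s^2,\qquad\log\int_Xe^{-\dot\Psi_t}\omega_{\Psi_t}^n\geq-cs-C_0s^2 \]
for all $t\in[0,T]$.
\end{proposition}

Ideally we would take $\Phi$ to be a geodesic whose endpoint $\varphi$ satisfies $e^{-\dot\Phi_T/p}\omega_\varphi^n=\nu[\varphi]$. The second inequality would then follow from \eqref{eq:gibbs}, \eqref{eq:duality} and \eqref{eq:nash}. We solve a regularised version of this equation instead.

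\begin{proof} Fix $T$. For $\varphi\in\mathcal{E}^1$ let $\Phi^\varphi$ be the geodesic from $0$ to $\varphi$ on $[0,T]$, and let
\[ h_\tau(\varphi)=\frac{\varphi-\Phi^\varphi_{T-\tau}}{\tau}\quad(0<\tau\leq T),\qquad h_0(\varphi)=\lim_{\tau\to0}h_\tau(\varphi). \]
By convexity $h_\tau(\varphi)$ increases as $\tau$ decreases. Comparison with the subgeodesic $\varphi-(1-t/T)\sup\varphi$ gives the upper bound in
\begin{equation}\label{eq:hbound}
\varphi/T\leq h_\tau(\varphi)\leq\sup\varphi/T.
\end{equation}
For smooth $\varphi$ we write $F_\varphi=\log(\omega_\varphi^n/\omega_0^n)$. Choose $a\geq1$ with $\Ric\omega_0^n+a\omega_0\geq0$. Let $\eps>0$ be small, and let $0<\kappa<\eps/n$. In this proof $C$ may depend on $T$, but not on $\eps$ or $\kappa$.

\medskip\noindent\emph{Step 1: the regularised equation.} Given $\varphi\in\cH(\omega_0)$, the Aubin-Yau theorem~\cite{Yau} provides a unique $\psi\in\cH(\omega_0)$ with
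\begin{equation}\label{eq:AY}
\eps F_\psi=\psi-(1-a\eps)\varphi.
\end{equation}
Let $P=e^{\kappa\Delta_{\omega_0}}$ be the heat operator, acting on functions and on measures. Set
\begin{gather*}
\nu=\nu[\psi],\qquad\sigma=(1-s^2)P\nu+s^2V_0^{-1}\omega_0^n,\\
\gamma=\Phi^\varphi_{T-\eps},\qquad\tilde\gamma=P\gamma+n\kappa,\qquad\tilde h=(\varphi-\tilde\gamma)/\eps.
\end{gather*}
We claim that there is a $\varphi\in\cH(\omega_0)$ with
\begin{equation}\label{eq:fixed}
e^{-\tilde h/p}\,\omega_\varphi^n=\sigma.
\end{equation}

To see this, given $b\in C^\infty(X)$, solve $F_\varphi=\varphi/(p\eps)+b$ and set
\[ b'=\log(\sigma/\omega_0^n)-\tilde\gamma/(p\eps). \]
The map $b\mapsto b'$ is continuous on $C^\infty(X)$, and its fixed points give solutions of \eqref{eq:fixed}. The maximum principle gives $\|\varphi\|_\infty\leq p\eps\|b\|_\infty$ and $\|\gamma\|_\infty\leq(1-\eps/T)\|\varphi\|_\infty$. For fixed $\kappa$, the function $\log(\sigma/\omega_0^n)$ is bounded in $C^\infty$ independently of $b$. So
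\[ \|b'\|_\infty\leq(1-\eps/T)\|b\|_\infty+C_{\eps,\kappa}. \]
A large $L^\infty$ ball in $C^\infty(X)$ is therefore mapped to itself, and its image is bounded in every $C^k$. The Schauder-Tychonoff theorem now gives a fixed point. From now on $\varphi$ denotes a solution of \eqref{eq:fixed}.

\medskip\noindent\emph{Step 2: energy bounds.} Since $\Delta_{\omega_0}\gamma\geq-n$, we have $\tilde\gamma\geq\gamma$, and so $\tilde h\leq h_\eps(\varphi)\leq h_0(\varphi)$. By (P1) and \eqref{eq:fixed},
\begin{equation}\label{eq:cost}
\int_Xe^{-\dot\Phi_0^\varphi/p}\omega_0^n=\int_Xe^{-h_0(\varphi)/p}\omega_\varphi^n\leq1.
\end{equation}
Jensen's inequality then gives $E(\varphi)=T\int_X\dot\Phi_0^\varphi\,\omega_0^n\geq-C$.

Next, $xe^{-x/p}\leq p$ for all $x$, and $\sigma\geq s^2V_0^{-1}\omega_0^n$. So \eqref{eq:fixed} implies $\tilde h\,\omega_0^n\leq pV_0s^{-2}\omega_\varphi^n$. Using \eqref{eq:hbound},
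\[ \frac1T\int_X\varphi\,\omega_0^n\leq\int_Xh_\eps(\varphi)\,\omega_0^n\leq\int_X\tilde h\,\omega_0^n+V_0\leq pV_0^2s^{-2}+V_0. \]
Hence $\varphi\leq RT$, for an integer $R>0$ independent of $T$, $\eps$ and $\kappa$.

The maximum principle applied to \eqref{eq:AY} gives $\psi\leq RT$. At a minimum of $F_\psi$ we have $\omega_\psi\geq(1-a\eps)\omega_\varphi+a\eps\omega_0\geq\eps\omega_0$. Therefore
\begin{equation}\label{eq:psilower}
F_\psi\geq n\log\eps,\qquad\text{that is,}\qquad\psi\geq(1-a\eps)\varphi+n\eps\log\eps.
\end{equation}
It follows that $\varphi$, $\psi$, and all points of $\Phi^\varphi$ and $\Phi^\psi$ lie in a fixed set $\cS_C$.

Applying $dd^c$ to \eqref{eq:AY} gives $\eps\Ric\omega_\psi^n\geq(1-a\eps)\omega_\varphi-\omega_\psi$. We take the trace with respect to $\omega_\psi$ and use $x-1\geq\log x$, to obtain
\begin{equation}\label{eq:scalar}
\eps S(\omega_\psi)\geq-n,\qquad\eps S(\omega_\psi)\geq F_\varphi-F_\psi-C\eps.
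\end{equation}

\medskip\noindent\emph{Step 3: the choice of $\kappa$.} In this step $\eps$ is fixed, and bounds may depend on $\eps$ but not on $\kappa$. Write $\nu=e^{-f}\omega_\psi^n$. By \eqref{eq:scalar} and \eqref{eq:extra}, $e^{-f}$ is bounded above. So $\Ent(\nu|\omega_\psi^n)$ is bounded, and then \eqref{eq:F0} and \eqref{eq:scalar} bound $\int_X|\nabla f|^2_{\omega_\psi}\,\nu$. By \eqref{eq:psilower} this bounds $\int_X|\nabla e^{-f}|_{\omega_\psi}^2\omega_0^n$. Since
\[ \Big(\int_X|\nabla e^{-f}|_{\omega_0}\,\omega_0^n\Big)^2\leq\int_X|\nabla e^{-f}|^2_{\omega_\psi}\,\omega_0^n\int_X\tr_{\omega_0}\omega_\psi\ \omega_0^n, \]
the function $e^{-f}$ is bounded in $W^{1,1}\cap L^\infty$. Hence it lies in a compact subset of $L^4$. The same is true of $e^{F_\psi}$, by \eqref{eq:AY} and (P3). So $\nu/\omega_0^n$ lies in a compact subset of $L^2$, and by (P3) so does $\gamma$.

As $\kappa\to0$, the operator $P$ tends to the identity uniformly on compact subsets of $L^2$. Let $\bar\sigma=(1-s^2)\nu+s^2V_0^{-1}\omega_0^n$. Both $\sigma$ and $\bar\sigma$ are at least $s^2V_0^{-1}\omega_0^n$, so \eqref{eq:fixed} gives
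\[ \big\|F_\varphi-h_\eps(\varphi)/p-\log(\bar\sigma/\omega_0^n)\big\|_{L^2}\to0. \]
We integrate against $\nu$ and use $\nu/\bar\sigma\leq(1-s^2)^{-1}$. For $\kappa$ small enough we obtain
\begin{equation}\label{eq:entphi}
p\Ent(\nu|\omega_\varphi^n)\leq-\int_Xh_\eps(\varphi)\,\nu+5s^2.
\end{equation}
For each $\eps$ we fix such a $\kappa$. Thus $\varphi$, $\psi$ and $\nu$ now depend only on $\eps$.

\medskip\noindent\emph{Step 4: entropy bounds.} Let $\mathsf{e}=\Ent(\nu|\omega_\psi^n)$, so that $\mathsf{e}\geq-\log V_0$. By \eqref{eq:scalar} and \eqref{eq:F0},
\begin{equation}\label{eq:entcompare}
\mathsf{e}-\Ent(\nu|\omega_\varphi^n)=\int_X(F_\varphi-F_\psi)\,\nu\leq\eps\cF(\omega_\psi,\nu)+C\eps\leq C\eps(1+|\mathsf{e}|).
\end{equation}
With \eqref{eq:entphi} and \eqref{eq:hbound}, this gives $\mathsf{e}\leq C+C\int_X|\varphi|\,\nu$ for small $\eps$. Adding the first inequality in \eqref{eq:extra}, and then using \eqref{eq:gibbs} and (P3), we get
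\[ \Ent(\nu|\omega_0^n)\leq C+C\int_X(|\varphi|+|\psi|)\,\nu\leq C+\frac12\Ent(\nu|\omega_0^n). \]
So $\Ent(\nu|\omega_0^n)$ is bounded, and hence so is $\mathsf{e}$. Now \eqref{eq:entphi} and \eqref{eq:entcompare} give
\begin{equation}\label{eq:entpsi}
p\Ent(\nu|\omega_\psi^n)\leq-\int_Xh_\eps(\varphi)\,\nu+5s^2+C\eps.
\end{equation}
By convexity $\Ent(\sigma|\omega_0^n)$ is also bounded. Since $\omega_\varphi^n\leq e^{R/p}\sigma$, the entropy of $\omega_\varphi^n$ is bounded too.

The bound on $\Ent(\nu|\omega_0^n)$ has the following consequence, which follows by applying \eqref{eq:gibbs} to $\Lambda|w|$ for large $\Lambda$.
\begin{enumerate}
\item[$(*)$] Suppose that a sequence of functions $w$ tends to $0$ in $L^1(\omega_0^n)$, and that $\int_Xe^{\Lambda|w|}\omega_0^n$ is bounded along the sequence for every $\Lambda$. Then $\int_X|w|\,\nu\to0$, uniformly over the measures $\nu$ above.
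\end{enumerate}

\medskip\noindent\emph{Step 5: the terminal velocity.} We show that along a sequence $\eps\to0$,
\begin{equation}\label{eq:velocity}
\limsup\int_X\big(h_0(\psi)-h_\eps(\varphi)\big)\,\nu\leq0.
\end{equation}
By (P2) we can choose the sequence so that $\varphi$ converges in $d_1$ to a potential $\varphi_\infty$ of finite entropy. Jensen's inequality gives $\int_XF_\psi\,\omega_0^n\leq0$. With \eqref{eq:psilower} this shows that $\eps F_\psi\to0$ in $L^1$, so $\psi\to\varphi_\infty$ in $L^1$. By \eqref{eq:psilower} and concavity, $\liminf E(\psi)\geq E(\varphi_\infty)$. Hence $\psi\to\varphi_\infty$ in $d_1$ as well.

Fix $\tau>0$. For $\eps\leq\tau$ we have $h_\eps(\varphi)\geq h_\tau(\varphi)$, and $\int_X|h_\tau(\psi)-h_\tau(\varphi)|\,\nu\to0$ by (P2) and $(*)$. Let $k_\tau=h_0(\psi)-h_\tau(\psi)\geq0$. It is then enough to prove that
\begin{equation}\label{eq:ktau}
\lim_{\tau\to0}\ \limsup_{\eps\to0}\int_Xk_\tau\,\nu=0.
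\end{equation}

We first prove this with $\omega_\psi^n$ in place of $\nu$. By (P1) and (P2),
\[ \lim_{\eps\to0}\int_Xk_\tau\,\omega_\psi^n=\frac{E(\varphi_\infty)}{T}-\int_Xh_\tau(\varphi_\infty)\,\omega_{\varphi_\infty}^n. \]
To see that this tends to $0$ with $\tau$ (compare \cite{DNL}), let $v_\tau=\Phi^{\varphi_\infty}_{T-\tau}$. Since $E$ is concave, and affine along the geodesic, for every $\Lambda>0$ we have
\[ \frac{E(\varphi_\infty)}{T}\leq\int_Xh_\tau(\varphi_\infty)\,\omega_{v_\tau}^n\leq\int_X\max\{h_0(\varphi_\infty),-\Lambda\}\,\omega_{v_\tau}^n. \]
By (P2), the measures $\omega_{v_\tau}^n$ have bounded entropy and converge weakly to $\omega_{\varphi_\infty}^n$. So their densities converge weakly in $L^1$. The last integrand is bounded, so we can let $\tau\to0$, and then $\Lambda\to\infty$. This gives $E(\varphi_\infty)/T\leq\int_Xh_0(\varphi_\infty)\,\omega_{\varphi_\infty}^n$, and the claim follows by monotone convergence.

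Now $k_\tau\leq R-\psi/T$ by \eqref{eq:hbound}. So for $\Lambda,\Lambda'>1$,
\[ \int_Xk_\tau\,\nu\leq\int_X(R-\psi/T-\Lambda)_+\,\nu+\Lambda\,\nu(\{e^{-f}>\Lambda'\})+\Lambda'\int_Xk_\tau\,\omega_\psi^n. \]
By $(*)$ and (P3), the first term is uniformly small if $\Lambda$ is large. The second is at most $C\Lambda/\log\Lambda'$, because $\mathsf{e}$ is bounded. Choosing $\Lambda$, then $\Lambda'$, then $\tau$, we obtain \eqref{eq:ktau}.

\medskip\noindent\emph{Step 6: conclusion.} By \eqref{eq:psilower} and the maximality of geodesics, $\dot\Phi_0^\psi\geq(1-a\eps)\dot\Phi_0^\varphi+n\eps\log\eps$. So \eqref{eq:cost} and H\"older's inequality give
\[ \int_Xe^{-\dot\Phi_0^\psi/p}\omega_0^n\leq1+o(1). \]
Take $\eps$ far along the sequence of Step 5. By (P1) we can choose a smooth subgeodesic $\Phi$ from $0$ to $\psi$ which is as close to $\Phi^\psi$ in $C^1$ as we wish. Then $\Phi_t\leq Rt$, and the first inequality of the proposition holds. By \eqref{eq:entpsi} and \eqref{eq:velocity} we can also arrange that
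\[ \int_X\dot\Phi_T\,\nu+p\Ent(\nu|\omega_\psi^n)\leq6s^2. \]
The $t$-derivative of the solution of \eqref{eq:flow} satisfies $\square\dot u=0$, so \eqref{eq:duality} gives $\int_X\dot\Psi_T\,\nu_s=\int_X\dot\Phi_T\,\nu$. From \eqref{eq:gibbs} and \eqref{eq:nash} we conclude that
\[ \log\int_Xe^{-\dot\Psi_T}\omega_{\Psi_T}^n\geq-\int_X\dot\Psi_T\,\nu_s-\Ent(\nu_s|g_s^n)\geq-c_1s-6s^2. \]
By Lemma~\ref{lem:subgeodesic} the same bound holds for every $t\leq T$.
\end{proof}

\subsection{From subgeodesics to test-configurations}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:selection}] We may assume \eqref{eq:hyp}, since otherwise the supremum is infinite. Apply Proposition~\ref{prop:key} with $T=j$ for $j=1,2,\dots$, and subtract $Rt$ from each subgeodesic. We obtain smooth subgeodesics $\Phi^j_t\leq0$ starting at $0$. Since $\Phi_t^j\geq t\dot\Phi_0^j$, they and $\Psi_t^j=\cR(\Phi^j_t)$ satisfy
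\begin{gather}
p\log\int_Xe^{-\Phi^j_t/(pt)}\omega_0^n\leq R+s^2,\label{eq:ray1}\\
\log\int_Xe^{-\dot\Psi^j_t}\omega_{\Psi^j_t}^n\geq R-cs-C_0s^2.\label{eq:ray2}
\end{gather}
By convexity and Jensen's inequality, $E(\Phi_t^j)\geq t\int_X\dot\Phi_0^j\,\omega_0^n\geq-Ct$. So (P3) gives
\begin{equation}\label{eq:ray3}
\log\int_Xe^{-\Lambda\Phi_t^j}\omega_0^n\leq C_\Lambda(1+t)\quad\text{for every }\Lambda>0,
\end{equation}
with constants independent of $j$. Passing to a subsequence, $\Phi^j$ converges in $L^1_{\mathrm{loc}}$ to a subgeodesic ray $U\leq0$, and $\Phi_t^j\to U_t$ in $L^1(X)$ for almost every $t$. For these $t$, Fatou's lemma shows that $U_t$ satisfies \eqref{eq:ray1} and \eqref{eq:ray3}. Being bounded above, $U$ extends to an $\omega_0$-plurisubharmonic function on $X\times\{|z|<1\}$.

We first construct a test-configuration for $L'$, as in \cite[Section 5]{BBJ}. Let $\mathfrak{a}$ be the ideal sheaf of holomorphic functions $w$ for which $|w|^2e^{-kU}$ is locally integrable. It is $S^1$-invariant, and trivial over $z\neq0$ by \eqref{eq:ray3}. So it extends to a $\C^*$-invariant ideal on $X\times\C$. By Nadel vanishing and Castelnuovo-Mumford regularity, there is a $k_0$ such that $\mathcal{O}((k+k_0)L')\otimes\mathfrak{a}$ is globally generated for all sufficiently divisible $k$. Let $\X$ be a model on which $\mathfrak{a}$ becomes $\mathcal{O}(-D)$. Then
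\[ \cL'=\pi^*L'-(k+k_0)^{-1}D \]
is a test-configuration with $\phi'\leq0$. Its Fubini-Study potential $\Gamma'$ satisfies $(k+k_0)\Gamma'=\log|\mathfrak{a}|^2+O(1)$. By the definition of $\mathfrak{a}$,
\begin{equation}\label{eq:int1}
\int_1^\infty e^{-t}\int_Xe^{(k+k_0)\Gamma'_t-kU_t}\,\omega_0^n\,dt<\infty.
\end{equation}
The Ohsawa-Takegoshi theorem gives $kU\leq\log|\mathfrak{a}|^2+O(1)$~\cite{Dem}. As $U\leq0$, this implies $U\leq\Gamma'+O(1)$.

Let $\Theta'$ be the geodesic ray of $\cL'$ starting at $0$, so that $U\leq\Theta'+C$. Maximality on $[0,T]$ gives $U_t\leq\Theta'_t+Ct/T$ for every $T$, and hence $U\leq\Theta'$. We let $t\to0$ in \eqref{eq:ray1} and use (P4), to obtain
\begin{equation}\label{eq:upper}
p\log Z_{1/p}(\cL')\leq R+s^2.
\end{equation}

Let $\cL$ be the test-configuration for $L$ given by Proposition~\ref{prop:lc}, and let $\Gamma$ be its Fubini-Study potential relative to $\omega_s$. We claim that if $k$ is large enough, then
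\begin{equation}\label{eq:lower}
\log Z(\cL)\geq R-cs-C_0s^2.
\end{equation}
Granting this, Proposition~\ref{prop:lc} and \eqref{eq:upper} give $\mu_\lambda(\X,\cL,1)\leq c+C_0s$. Letting $s\to0$ then proves the theorem.

To prove \eqref{eq:lower}, fix $\eta\in(0,1/2)$. Since $\phi_0\leq\phi'_0\leq0$, by \eqref{eq:Gamma} we may normalise $\Gamma\leq0$. Since $\phi\leq\phi'+sA$, we also have $e^{(\Gamma-\Gamma')/s}\leq C\prod|e_i|^{-2b_iA_i}$. On the other hand, by the definition of $\cK$, the pullback of $\omega_0^n\wedge i\,dz\wedge d\bar z/|z|^2$ to $\X$ is comparable to $\prod|e_i|^{2b_iA_i-2}$ times a smooth volume form. As $e^{-\eta t}$ is comparable to $\prod|e_i|^{2\eta b_i}$, it follows that
\begin{equation}\label{eq:int2}
\int_1^\infty e^{-\eta t}\int_Xe^{(\Gamma_t-\Gamma_t')/s}\,\omega_0^n\,dt<\infty.
\end{equation}
Write
\[ \frac{(1-\eta)\Gamma-U}{s}=(1-\eta)\frac{\Gamma-\Gamma'}{s}+\alpha\big((k+k_0)\Gamma'-kU\big)-\alpha'\frac Us, \]
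where
\[ \alpha=\frac{1-\eta}{s(k+k_0)},\qquad\alpha'=1-\frac{(1-\eta)k}{k+k_0}. \]
We take $k$ so large that $\alpha\leq\eta/4$ and $\alpha'\leq2\eta$. The last term is then at most $\frac\eta4(-8U/s)$. Define $q>1$ by $q^{-1}=(1-\eta)+\alpha+\eta/4$.

By \eqref{eq:int1} and \eqref{eq:int2}, there are arbitrarily large $t$ at which the two inner integrals are at most $e^t$ and $e^{\eta t}$ respectively, and at which $\Phi_t^j\to U_t$. For such $t$, H\"older's inequality and \eqref{eq:ray3} give
\[ \log\big\|e^{((1-\eta)\Gamma_t-U_t)/s}\big\|_{L^q}<C_1\eta t, \]
where $C_1$ is independent of $\eta$, $k$ and $t$. By \eqref{eq:ray3} the same inequality holds with $\Phi_t^j$ in place of $U_t$, once $j$ is large. Lemma~\ref{lem:barrier}, with $r=s$ and $v=(1-\eta)\Gamma_t\geq\Gamma_t$, now gives
\[ \Psi_t^j\geq\Gamma_t-C_1\eta t-C, \]
with $C$ independent of $t$ and $j$.

Let $\Theta$ be the geodesic ray of $\cL$ starting at $\Psi_0^j=\cR(0)$. By the above we can fix $t$ and $j$ with $\Theta_t\leq\Psi_t^j+2C_1\eta t$. Let $\Xi$ be the geodesic from $\cR(0)$ to $\Psi_t^j$ on $[0,t]$. Maximality of $\Xi$ gives $\dot\Theta_0\leq\dot\Xi_0+2C_1\eta$. Since $\Psi^j$ is a subgeodesic with the same endpoints, it also gives $\dot\Xi_t\leq\dot\Psi_t^j$. By (P4) and (P1),
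\[ e^{2C_1\eta}Z(\cL)\geq\int_Xe^{-\dot\Xi_0}\omega_{\Xi_0}^n=\int_Xe^{-\dot\Xi_t}\omega_{\Xi_t}^n\geq\int_Xe^{-\dot\Psi_t^j}\omega_{\Psi_t^j}^n. \]
Choosing $\eta$ with $2C_1\eta\leq s^2$, we see that \eqref{eq:lower} follows from \eqref{eq:ray2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}] One inequality is Theorem~\ref{thm:inoue}. For the other, let $c>\sup_\omega\mu_\lambda(\omega)$, and apply Theorem~\ref{thm:selection} to the map given by Lemma~\ref{lem:selection}. This shows that the right hand side of \eqref{eq:main} is at most $c$.
\end{proof}

\section{Positive values of the parameter}

\subsection{Fano manifolds}

Let $X$ be Fano, with $L=-K_X$ and $V=L^n$. The Ricci potential of $\omega$ is defined by $\Ric\omega^n-\omega=dd^ch$ and $\int_Xe^h\omega^n=V$. Following \cite{His23,HL}, and up to sign and scale, we write the H-invariant as
\[ H(\X,\cL,\rho)=-V\rho\min_i(A_i+\phi_i)-V\log\frac{Z_\rho(\cL)}{V}. \]
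On special degenerations this agrees with the invariant of \cite{DS}. He's argument~\cite{He}, based on convexity of the Ding functional, shows that it is a lower bound for $H(\omega)$. The converse is a special case of Theorem~\ref{thm:selection}.

\begin{corollary}\label{cor:fano} We have $\inf_\omega H(\omega)\leq\sup H(\X,\cL,\rho)$.
\end{corollary}

\begin{proof} The measure $\nu_\omega=V^{-1}e^h\omega^n$ satisfies $\Ric\nu_\omega=\omega$. So by \eqref{eq:F},
\[ W_1(\omega,\nu_\omega)=n+\log V-H(\omega)/V. \]
Since $\cK+\cL=D_{A+\phi}$, the formulae \eqref{eq:dZ} give
\begin{align*}
\mu_1(\X,\cL,\rho)&=n+\log Z_\rho(\cL)+\rho\int_{\X_0}(A+\phi)G\,\Omega^n\\
&\geq n+\log V-H(\X,\cL,\rho)/V.
\end{align*}
Now apply Theorem~\ref{thm:selection} with $\lambda=1$.
\end{proof}

\subsection{Curves of large genus}

\begin{proof}[Proof of Theorem~\ref{thm:counter}] Fix $\lambda>0$ and an even integer $N>2e\lambda$. Let $L$ have degree $d$ on a curve $X$ of genus $g$, where $2g-2=Nd$. We will show that if $d$ is large, then for all $\omega$ and all $(\X,\cL,\rho)$,
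\begin{equation}\label{eq:gap}
\mu_\lambda(\omega)\leq\lambda(2+\log2-\log N)<\lambda-\lambda\log\lambda\leq\mu_\lambda(\X,\cL,\rho).
\end{equation}
The middle inequality holds by the choice of $N$.

For the first inequality, let $\omega_h\in c_1(K_X)$ be the hyperbolic metric. On the unit disc, the normalised Lebesgue measure is $\frac12(1-|w|^2)^2\omega_h$. For $x\in X$, let $\nu_x$ be its pushforward under a universal covering map that sends $0$ to $x$. Locally the density of $\nu_x$ is a convergent sum of squared moduli of holomorphic functions, namely the derivatives of the local inverses of the covering. So $\nu_x$ is smooth and positive, with $\Ric\nu_x\leq0$. By \eqref{eq:F} we get $\cF(\omega,\nu_x)\leq0$ for every $\omega$. Pushing forward increases the density with respect to $\omega_h$, so
\[ \Ent(\nu_x|\omega_h)\geq\int_0^1\log\big(\tfrac12(1-t)^2\big)\,dt=-2-\log2. \]
The density $(\nu_x/\omega_h)(y)$ is symmetric in $x$ and $y$. Therefore the average of $\nu_x$ over $x$, with respect to $\omega_h$, is $\omega_h/(Nd)$. The average of $\int_X\log(\omega_h/\omega)\,\nu_x$ is then at least $\log N$, by Jensen's inequality. So for some $x$ we have $\Ent(\nu_x|\omega)\geq\log N-2-\log2$, and the first inequality in \eqref{eq:gap} follows.

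For the last inequality, note that any model is obtained from $X\times\C$ by successively blowing up fixed points of the central fibre, lying over finitely many points $x_1,\dots,x_l\in X$. In local coordinates near $(x_i,0)$ these blowups are toric. So $\X_0$ consists of $Y_0$ and $l$ chains of rational curves. The strict transform $\Sigma_i$ of $\{x_i\}\times\C$ meets the far end of the $i$-th chain in a point $q_i$, and
\[ \cK=\pi^*\Big(K_X+\sum x_i\Big)-\sum\Sigma_i. \]
Let $G_+$ and $G_-$ be the maximum and minimum of $G$ on $\X_0$. By \eqref{eq:mbound}, $G=G_-$ on $Y_0$. The $\C^*$-orbits in a chain all point in the same direction, and $\Omega\geq0$, so $G$ is monotonic along each chain. Thus $G_+=G(q_i)$ for some $i$, unless $G$ is constant. In either case
\[ -d\log Z_\rho[\cK]=\sum_i\big(G(q_i)-G_-\big)-(2g-2)G_-\geq G_+-(2g-1)G_-. \]
Since $\int_{\X_0}G\,\Omega=1$ and $\int_{\X_0}\Omega=d$, we have $dG_-\leq1$, and
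\begin{equation}\label{eq:curve}
\mu_\lambda(\X,\cL,\rho)\geq G_+-\lambda\log G_+-(N+1)dG_-+\lambda\int_{\X_0}G\log\frac{G_+}{G}\,\Omega.
\end{equation}
Choose $\delta>0$, independent of $d$, with $-\lambda\log\delta-(N+1)\geq\lambda-\lambda\log\lambda$. If $G_+\leq\delta$, then \eqref{eq:curve} gives the required bound.

Suppose that $G_+>\delta$ and $d\geq2/\delta$. The function $t\log(G_+/t)$ is concave on $[G_-,G_+]$, so it lies above its chord. This gives
\[ \int_{\X_0}G\log\frac{G_+}{G}\,\Omega\geq\frac{dG_+-1}{G_+-G_-}\,G_-\log\frac{G_+}{G_-}\geq\frac{dG_-}{2}\log(\delta d). \]
Once $\lambda\log(\delta d)\geq2(N+1)$, the sum of the last two terms in \eqref{eq:curve} is non-negative. Since $t-\lambda\log t\geq\lambda-\lambda\log\lambda$ for all $t>0$, this proves \eqref{eq:gap}.
\end{proof}

\begin{remark} By Theorem~\ref{thm:selection}, in these examples almost minimisers of $W_\lambda(\omega,\cdot)$ cannot be chosen continuously in $\omega$. It would be interesting to determine, for a given $(X,L)$, the positive values of $\lambda$ for which \eqref{eq:main} holds. For example, we do not know whether it holds for all $\lambda\in(0,1)$ when $L=-K_X$.
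\end{remark}

\end{document}
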